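\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{\scshape Theorem}[section]
\newtheorem{proposition}[theorem]{\scshape Proposition}
\newtheorem{lemma}[theorem]{\scshape Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\scshape Remark}
\newtheorem{problem}[theorem]{\scshape Problem}

\newcommand{\pf}{\operatorname{\mathsf{pf}}}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\DA}{\mathsf{DA}}
\newcommand{\OA}{\mathsf{OA}}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\OT}{\mathsf{OT}}
\numberwithin{equation}{section}

\begin{document}
\title[GOE and GSE fluctuations in symmetry classes]{GOE and GSE fluctuations of symmetric alternating sign matrices and symmetric domino tilings of the Aztec diamond}
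\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the fluctuations of the frozen corner on the axis of symmetry of a uniformly random diagonally or off-diagonally symmetric alternating sign matrix. They are of order $n^{1/3}$. The limit is the GOE Tracy--Widom distribution in the diagonal class and the GSE Tracy--Widom distribution in the off-diagonal class. We prove the same for the two corresponding classes of domino tilings of the Aztec diamond, and in all four cases we find the limit law of the height function near the frozen boundary. The proof rests on an exact formula for the six-vertex model on a triangle and does not use any product formula.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Symmetry classes and frozen corners}

An \emph{alternating sign matrix} (ASM) is a square matrix over $\{0,1,-1\}$ in which the non-zero entries of every row and column read $1,-1,\dots,-1,1$. The Aztec diamond $AD(n)$ contains an $n\times n$ array of $2\times2$ \emph{cells}. Given a domino tiling, write $1$, $0$ or $-1$ in a cell that contains two, one or no complete dominoes. The result is an ASM, and the tilings with a given ASM differ by independent flips in the cells marked $1$ (see \cite{EKLP,Ciucu}). We index the cells so that the main diagonal of the matrix is the vertical diagonal of $AD(n)$.

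We study the uniform measure on each of the following classes of order $n$.
\begin{itemize}
\item $\DA$: diagonally symmetric ASMs.
\item $\OA$: off-diagonally symmetric ASMs, that is, symmetric ASMs with zero diagonal \cite{Kup}.
\item $\DT$: tilings of $AD(n)$ that are symmetric about the vertical diagonal.
\item $\OT$: off-diagonally symmetric tilings, that is, those in $\DT$ whose ASM has zero diagonal \cite{Lee}.
\end{itemize}
We call $\DA,\DT$ the \emph{diagonal} classes and $\OA,\OT$ the \emph{off-diagonal} classes. In the latter, $n$ is even. If $A$ is the random ASM, put
\[
N_n(s)=\sum_{i,j\le s}A_{ij},\qquad X_n=\max\{s: N_n(s)=0\}.
\]
The corner sum $N_n$ is, up to an affine change, the height function on the axis of symmetry. It vanishes exactly when the $s\times s$ corner of $A$ is zero, so $X_n$ is the size of the \emph{frozen corner}.

\subsection{Earlier work}

Kuperberg \cite{Kup} gave a product formula for the size of $\OA$. No product formula is known or expected for the other three classes. Pfaffian formulas were found by Lee \cite{Lee} for $\OT$ and $\DT$ (see also \cite{Lee2,PS}), and by Behrend, Fischer and Koutschan \cite{BFK} for $\DA$.

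Without symmetry, the frozen boundary is well understood. Johansson \cite{Joh} proved that in the Aztec diamond it has GUE Tracy--Widom fluctuations. For uniform ASMs, Aggarwal \cite{Agg} established the arctic curve, and Bufetov and Obukhov \cite{BO} the limit shape. Colomo and Pronko \cite{CP} conjectured a determinant formula for the law of $X_n$, leading to GUE fluctuations. See Li \cite{Li} and Fischer and Reibnegger \cite{FR} for this formula, and Liao \cite{Liao} for convergence to the Airy line ensemble. Ayyer, Chhita and Johansson \cite{ACJ} obtained the GOE distribution for a different statistic, the maximum of the top path of an unrestricted ASM.

Diagonal symmetry changes GUE into GOE or GSE for longest increasing subsequences \cite{BR} and in the \emph{stochastic} half-space six-vertex model \cite{BBCW,He}. The outgoing boundary of that model is free, whereas ours is fixed and our weights lie in the disordered regime. To our knowledge, the fluctuations of $X_n$ were not known in any of the four classes above.

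\subsection{Main results}

Let $t_0(r)=1$ and
\[
t_m(r)=\frac1{m!}\int_{(0,\infty)^m}\det[\Ai(x_i+x_j+r)]_{i,j=1}^m\,dx .
\]
The GOE and GSE Tracy--Widom distribution functions are
\[
F_1(r)=\sum_{m\ge0}(-1)^mt_m(r),\qquad F_4(r)=\sum_{m\ge0}t_{2m}(r);
\]
see \cite{FS,For,Bor}. In this normalization $F_4$ is also the law of the second largest point of the GOE edge process. Put
\[
(\kappa,\tau)=\Big(1-\tfrac{\sqrt3}{2},\ 2^{-4/3}3^{-1/6}\Big)\ \text{ for }\DA,\OA,\qquad
(\kappa,\tau)=\Big(\tfrac{2-\sqrt2}{4},\ 2^{-11/6}\Big)\ \text{ for }\DT,\OT .
\]

\begin{theorem}\label{thm.main1}
For every real $r$,
\[
\lim_{n\to\infty}\PP\Big(\frac{\kappa n-X_n}{\tau n^{1/3}}\le r\Big)=
\begin{cases}F_1(r)&\text{in the classes $\DA$ and $\DT$,}\\ F_4(r)&\text{in the classes $\OA$ and $\OT$.}\end{cases}
\]
\end{theorem}

This follows by taking $s_n=\lceil\kappa n-r\tau n^{1/3}\rceil$ and $x=0$ in our second theorem.

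\begin{theorem}\label{thm.main2}
Let $s_n=\kappa n-r\tau n^{1/3}+o(n^{1/3})$. Then $N_n(s_n)$ converges in distribution. The probability generating function of the limit is
\begin{align*}
G_1(x)&=\sum_{m\ge0}(1-x^2)^m\big(t_{2m}(r)+(x-1)t_{2m+1}(r)\big)&&\text{in the diagonal classes,}\\
G_4(x)&=\sum_{m\ge0}(1-x^2)^m\,t_{2m}(r)&&\text{in the off-diagonal classes.}
\end{align*}
\end{theorem}

\begin{remark}
By \cite{For,Bor}, $G_1$ is the generating function of the number of GOE edge points in $(r,\infty)$, and $G_4$ that of twice the number of GSE edge points. So the theorem gives the limit law of the place where the corner sum first reaches any fixed level.
\end{remark}

Section \ref{sec.pre} sets up the six-vertex model. Section \ref{sec.exact} expresses the law of $N_n(s)$ through the inverse of a single skew-symmetric matrix. We estimate that inverse in Section \ref{sec.inv} and prove Theorem \ref{thm.main2} in Section \ref{sec.proof}. Section \ref{sec.open} lists open problems, and Appendix \ref{sec.app} contains two elementary inequalities.

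\section{Preliminaries}\label{sec.pre}

\subsection{Pfaffians}

Let $F$ be a skew-symmetric matrix, $f$ a vector and $J=(j_1,\dots,j_m)$ a list of indices. For even $m$, let $\pf_J(F,f)$ be the Pfaffian of $[F_{j_a,j_b}]$. For odd $m$, first border this matrix with the initial row $(0,f_{j_1},\dots,f_{j_m})$ and the matching column. These numbers are the coefficients of $(1+f)\wedge e^F$ in the exterior algebra. For functions $F(u,v)$ and $f(u)$ we write $\pf(F,f)(u_1,\dots,u_m)$.

We use two classical facts. If $F$ is invertible of even order $n$, $P=-F^{-1}$, $J=(1,\dots,m)$ and $J^c=(m+1,\dots,n)$, then Jacobi's identity reads
\begin{equation}\label{eq.jacobi}
\pf_{J^c}(F,f)=\pf(F)\,\pf_J(P,Pf).
\end{equation}
For $\Sigma(u,v)=\frac{v-u}{v+u}$, the identities of Schur and Cauchy give
\begin{equation}\label{eq.schur}
\pf(\Sigma,1)(u_1,\dots,u_m)^2\prod_{j}\frac1{2u_j}=\det\Big[\frac1{u_i+u_j}\Big].
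\end{equation}

\subsection{The six-vertex model on a triangle}

Each class has the data in Table \ref{tab.data}. The function $d$ is a normalization, first used in Section \ref{sec.formula}. Throughout,
\[
\lambda=\omega-u,\qquad \lambda'=\omega-v,\qquad \gamma=\pi-4\omega,\qquad \alpha=\frac{\pi}{4\omega},
\]
\[
a(u)=\sin(u+\gamma),\quad b(u)=\sin u,\quad c=\sin\gamma,\quad h_0(u)=\sin2u,\quad h_-(u)=h_+(-u).
\]

\begin{table}[htb]
\centering
\begin{tabular}{c|c|c|c}
Class&$\omega$&$h_+(u)$&$d(u)$\\ \hline
$\DA$&$\pi/6$&$\cos u$&$\cos u\cos2\lambda$\\
$\OA$&$\pi/6$&$0$&$\sin2u\cos\lambda$\\
$\DT$&$\pi/8$&$2^{1/4}\cos\lambda$&$(\cos\lambda+\sin\lambda)\cos2\lambda$\\
$\OT$&$\pi/8$&$0$&$\sin2u\cos\lambda$
\end{tabular}
\vspace{2mm}
\caption{The parameters of the four classes.}\label{tab.data}
\end{table}

Consider the grid with vertices $(i,j)$, $1\le i\le j\le n$. Line $i$ enters from the top, runs down column $i$, turns at $(i,i)$ and leaves along row $i$. It carries a parameter $u_i$. A symmetric ASM gives the state $\sum_{i'<i}A_{i'j}$ to the edge above $(i,j)$, and the state $1-\sum_{j'\le j}A_{ij'}$ to the edge on its right. This is a bijection onto the $\{0,1\}$-labelings in which all lines enter and leave in state $0$ and the sum of the states is conserved at each crossing \cite{BFK}.

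A crossing $(i,j)$ has weight $a(u_i+u_j)$ if the two lines have equal states, $b(u_i+u_j)$ if they keep different states, and $c$ if they exchange different states. The last case is $A_{ij}\neq0$. The vertex $(i,i)$ has weight $h_+(u_i)$, $h_-(u_i)$ or $h_0(u_i)$ if the line stays in state $0$, stays in state $1$, or changes state. These cases are $A_{ii}=1,-1,0$. Let $Z_n(u_1,\dots,u_n)$ be the partition function. Thus
\[
Z_1=h_+,\qquad Z_2(u,v)=h_+(u)h_+(v)a(u+v)+c\,h_0(u)h_0(v).
\]

At $u_1=\dots=u_n=\omega$ these weights give the law of our random matrix. Indeed, every zero entry has weight $\sin2\omega$, and in $\DA,\OA$ so does every other allowed entry. In $\DT,\OT$ an allowed non-zero entry has relative weight $\sqrt2$ above the diagonal, and $2^{3/4}$ or $2^{1/4}$ on it, according as it is $1$ or $-1$. Since $\sum A_{ij}=n$, the product of these weights is
\begin{equation}\label{eq.two}
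2^{-n/4}\,2^{\#\{i\le j\,:\,A_{ij}=1\}},
\end{equation}
which is proportional to the number of symmetric tilings with matrix $A$.

The next theorem holds for any $\gamma$ and any linear combination $h_+$ of $\cos u$ and $\sin u$. The case $h_\pm=0$ is due to Kuperberg \cite{Kup}.

\begin{theorem}[Behrend, Fischer, Koutschan \cite{BFK}; Garbali, de Gier, Mead, Wheeler \cite{GGMW}]\label{thm.pf}
Let $Q(u,v)=\dfrac{\sin(v-u)\,Z_2(u,v)}{a(u+v)\,b(u+v)}$. Then
\[
Z_n(u_1,\dots,u_n)=\prod_{i<j}\frac{a(u_i+u_j)\,b(u_i+u_j)}{\sin(u_j-u_i)}\ \pf(Q,h_+)(u_1,\dots,u_n).
\]
\end{theorem}

Let $R_{ij}(u)$ and $K_i(u)$ be the operators on $(\mathbb C^2)^{\otimes n}$ whose entries are the crossing and diagonal weights. They are symmetric matrices, and $R_{ij}(-u)R_{ij}(u)=a(-u)a(u)$, while $K_i(-u)K_i(u)$ is a scalar. Put
\[
T(\uu)=(K_nR_{n-1,n}\cdots R_{1,n})\cdots(K_2R_{12})K_1,\qquad K_i=K_i(u_i),\quad R_{ij}=R_{ij}(u_i+u_j),
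\]
so that $Z_n=\langle0^n|T|0^n\rangle$. Let $\check R_i(u)$ be $R_{i,i+1}(u)/a(u)$ followed by the swap of the factors $i$ and $i+1$, and let $\sigma_i$ swap $u_i$ and $u_{i+1}$. The Yang--Baxter and reflection equations (see \cite{BFK}) give
\begin{equation}\label{eq.exch}
T(\sigma_i\uu)\,\check R_i(u_{i+1}-u_i)=\check R_i(u_{i+1}-u_i)\,T(\uu).
\end{equation}

\subsection{Reduction to even order}

\begin{lemma}\label{lem.mono}
In the diagonal classes, $N_{n-1}(s)$ stochastically dominates $N_n(s)$ for $s<n$.
\end{lemma}

\begin{proof}
The corner-sum arrays $\big(\sum_{i'\le i,\,j'\le j}A_{i'j'}\big)_{i\le j}$ of symmetric ASMs form a distributive lattice, in which a cover raises one entry by $1$. The uniform measure satisfies the FKG lattice condition.

So does \eqref{eq.two}. It suffices to check this for two commuting covers. If both affect the entry $A_{ij}$, they occur at opposite corners of $(i,j)$. Then $A_{ij}$ equals $\mp1,0,0,\pm1$ at the bottom, the two middle and the top elements, so the indicator of $A_{ij}=1$ is supermodular.

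Conditioning on the increasing event $N_n(n-1)=n-1$, that is, on $A_{nn}=1$, gives the measure of order $n-1$. The FKG inequality completes the proof.
\end{proof}

An odd order is squeezed between its two even neighbours. It therefore suffices to prove Theorem \ref{thm.main2} for even $n$.

\section{Enumeration by corner sum}\label{sec.exact}

\subsection{Cutting off a corner}

For symmetric rational functions $F$ and $G$ of $l$ and $k$ variables $e^{\ii u_j}$, define the \emph{shuffle product}
\[
(F*G)(\uu)=\sum_{J\subset[l+k],\ |J|=l}F(\uu_J)\,G(\uu_{J^c})\prod_{j\in J,\ i\notin J}\frac{a(u_i-u_j)}{b(u_i-u_j)} .
\]
It is associative, and we extend it to formal sums graded by the number of variables.

Call a function $v(\uu)$ with values in $(\mathbb C^2)^{\otimes s}$ \emph{covariant} if $v(\sigma_i\uu)=\check R_i(u_{i+1}-u_i)v(\uu)$ for all $i$. Call it \emph{contravariant} if this holds with $\check R_i(u_i-u_{i+1})$. Write $v_J$ for the component whose zeros are at the positions in $J$. For $|J|=l$ put
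\[
\hat v_J=v_{\{s-l+1,\dots,s\}}(\uu_{J^c},\uu_J),\qquad \hat v'_J=v'_{[l]}(\uu_J,\uu_{J^c})
\]
when $v$ is covariant and $v'$ is contravariant. The order inside each block is irrelevant, because $\check R_i$ fixes a pair of equal states. The next lemma is a form of the orthogonality of weight functions, familiar from the algebraic Bethe ansatz (compare \cite{MS}).

\begin{lemma}\label{lem.pair}
For generic $\uu$,
\[
\sum_{|J|=l}v_Jv'_J=\sum_{|J|=l}\hat v_J\,\hat v'_J\prod_{j\in J,\ i\notin J}\frac{a(u_i-u_j)}{b(u_i-u_j)} .
\]
\end{lemma}

\begin{proof}
Order $l$-subsets componentwise. Applying the exchange relation along a shortest permutation shows that $\hat v_J$ is a linear combination of the $v_I(\uu)$ with $I\ge J$. The coefficient of $v_J$ is the product of $(b/a)(u_i-u_j)$ over $j\in J$, $i\notin J$, $j<i$. Likewise $\hat v'_J$ is triangular in the $v'_I(\uu)$ with $I\le J$. Hence the left side equals $\sum C_{J,J'}(\uu)\hat v_J\hat v'_{J'}$, where the coefficients do not depend on $v,v'$ and vanish unless $J'\le J$.

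By the Yang--Baxter equation and $\check R_i(u)\check R_i(-u)=1$, arbitrary values of $v$ and $v'$ at $\uu$ extend to its orbit under permutations. So the coefficients are unique. Permuting $\uu$ leaves the left side unchanged and relabels the $\hat v_J$ and $\hat v'_{J'}$. It therefore suffices to compute $C_{J,J'}$ for $J=[l]$. Then only $J'=J$ occurs, and $C_{J,J}$ is the reciprocal of the product above.
\end{proof}

Put
\[
Y_l=\frac{Z_l(u_1,\dots,u_l)}{\prod_ih_0(u_i)\prod_{i<j}b(u_i+u_j)},\qquad
\widetilde Y_l=(-1)^l\,Y_l\big|_{\gamma\to-\gamma},\qquad
\widetilde Q=Q\big|_{\gamma\to-\gamma},
\]
where the substitution leaves $h_0$ and $h_\pm$ unchanged. Let $Y=\sum_{l\ge0} Y_l$ and $\widetilde Y=\sum_{l\ge0}\widetilde Y_l$.

\begin{lemma}\label{lem.inverse}
$Y*\widetilde Y=\widetilde Y*Y=1$.
\end{lemma}

\begin{proof}
By \eqref{eq.exch}, $v=T(\uu)|0^s\rangle$ is covariant and $v'=T(-\uu)|1^s\rangle$ is contravariant. If the first $s-l$ rows of $v$ end in state $1$, then these rows are forced: each has one weight $h_0$, followed by weights $b$. Thus
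\begin{equation}\label{eq.vhat}
\hat v_J=Y_l(\uu_J)\prod_{i\le s}h_0(u_i)\prod_{i<j\le s}b(u_i+u_j).
\end{equation}
The same argument with the two states interchanged gives
\[
\hat v'_J=\widetilde Y_{s-l}(\uu_{J^c})\prod_{i\le s} h_0(-u_i)\prod_{i<j\le s} b(-u_i-u_j).
\]
Here we use that $u\to-u$ acts on the ratios $a/b$ and $c/b$ as $\gamma\to-\gamma$, and that $h_\mp(-u)/h_0(-u)=-h_\pm(u)/h_0(u)$. The number of weights $h_\pm$ has the parity of $s-l$, which accounts for the sign in $\widetilde Y_{s-l}$.

Since $T(-\uu)^{\mathsf T}T(\uu)$ is a scalar, $\sum_Jv_Jv'_J=0$ for $s\ge1$. Lemma \ref{lem.pair} now gives $Y*\widetilde Y=1$. As $Y_0=1$, the inverse is two-sided.
\end{proof}

Fix the parameters $u_{s+1},\dots,u_n$. Let $\mathcal Z(u_1,\dots,u_s)$ be $Z_n$ divided by
\[
\prod_{i\le s}h_0(u_i)\prod_{i<j\le s}b(u_i+u_j)\prod_{i\le s<j}a(u_i+u_j).
\]
We regard $\mathcal Z$ as a formal sum over the number of its arguments, with the last $n-s$ lines kept fixed. Let $\mathcal Z^{(l)}$ be the part in which the corner formed by the variable lines has sum $l$.

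\begin{proposition}\label{prop.shuffle}
$\mathcal Z^{(l)}=Y_l*\widetilde Y*\mathcal Z$.
\end{proposition}

\begin{proof}
Cut the $s$ horizontal edges between columns $s$ and $s+1$. The number of zeros on them is $N_n(s)$. The left part gives $v=T(\uu)|0^s\rangle$. The right part gives a vector $v'$, which is contravariant: by the Yang--Baxter equation, $\check R_i(u_i-u_{i+1})$ passes through its columns and is absorbed at the right boundary.

If the first $l$ rows enter the right part in state $0$, they carry only weights $a$. If all rows enter in state $1$, the corner sum is $0$. So \eqref{eq.vhat} and Lemma \ref{lem.pair} give $\mathcal Z^{(l)}=Y_l*\mathcal Z^{(0)}$. Summing over $l$ gives $\mathcal Z=Y*\mathcal Z^{(0)}$, and Lemma \ref{lem.inverse} applies.
\end{proof}

\subsection{An integral formula}\label{sec.formula}

From now on $n$ is even. Put
\[
w=w(u)=\tan\alpha\lambda,\qquad z=\frac1w=\tan\Big(\frac\pi4+\alpha u\Big),\qquad \nu(u)=\frac{\cos\alpha\lambda}{d(u)} .
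\]
Define Taylor coefficients at $u=v=\omega$ by
\[
M(w,w')=\nu(u)\nu(v)Q(u,v)=\sum_{i,j\ge0}m_{ij}w^iw'^j,\qquad \nu(u)h_+(u)=\sum_{j\ge0}\beta_jw^j,
\]
where $w'=w(v)$. Let $M_n=[m_{ij}]_{0\le i,j<n}$. It is invertible for large even $n$ by Lemma \ref{lem.norm} below, and we set
\[
\Lambda_n(z,y)=-\sum_{i,j<n}(M_n^{-1})_{ij}z^iy^j,\qquad \Pi_n(z)=-\sum_{i,j<n}(M_n^{-1})_{ij}z^i\beta_j .
\]
For $m=l+k$ define
\[
\Phi_{l,k}(\uu)=\pf(Q,h_+)(u_1,\dots,u_l)\ \pf(\widetilde Q,h_+)(u_{l+1},\dots,u_m)\prod_{i<j\le m}I_{ij},
\]
\[
I_{ij}=\frac{a(u_i+u_j)}{a(u_i-u_j)\,a(u_j-u_i)}\times
\begin{cases}a(u_i+u_j),&j\le l,\\ a(u_j-u_i),&i\le l<j,\\ a(-u_i-u_j),&l<i.\end{cases}
\]

\begin{theorem}\label{thm.exact}
Let $W(u)=\Big(\dfrac{\sin(3\omega+u)}{\sin(3\omega-u)}\Big)^{s}\Big(\dfrac{\sin(\omega-u)}{\sin(\omega+u)}\Big)^{n-s}$. If $M_n$ is invertible, then
\begin{multline}\label{eq.exact}
\PP(N_n(s)=l)=\sum_{k\ge0}\frac{(-1)^{k(k+1)/2}}{l!\,k!}\oint\!\cdots\!\oint\pf(\Lambda_n,\Pi_n)(z_1,\dots,z_{l+k})\\
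\times\Phi_{l,k}(\uu)\prod_{j=1}^{l+k}\nu(u_j)W(u_j)\frac{a(2u_j)}{c}\,\frac{dw_j}{2\pi\ii\,w_j},
\end{multline}
where each $u_j$ runs over a small positively oriented circle around $\omega$.
\end{theorem}

\begin{proof}
Take generic $u_1,\dots,u_n$ near $\omega$, let $P=-[Q(u_i,u_j)]^{-1}$, and put
\[
W(u)=\prod_{i\le s}\frac{a(u_i-u)}{a(u_i+u)}\prod_{i>s}\frac{b(u_i-u)}{b(u_i+u)} .
\]
For $J\subset[s]$, Theorem \ref{thm.pf} and \eqref{eq.jacobi} give
\begin{multline*}
\frac{\mathcal Z(\uu_{[s]\setminus J})}{\mathcal Z(\uu_{[s]})}\prod_{j\in J,\ i\in[s]\setminus J}\frac{a(u_i-u_j)}{b(u_i-u_j)}\\
=\pf_J(P,Ph_+)\prod_{j\in J}h_0(u_j)W(u_j)\frac{a(2u_j)}c
\prod_{\substack{i,j\in J\\ i<j}}\frac{\sin(u_j-u_i)\,a(u_i+u_j)}{a(u_i-u_j)\,a(u_j-u_i)} .
\end{multline*}
Insert this in Proposition \ref{prop.shuffle} and apply Theorem \ref{thm.pf} to $Y_l$ and $\widetilde Y_k$. Under $\gamma\to-\gamma$ the function $a(u)$ becomes $-a(-u)$. Hence
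\[
\frac{\mathcal Z^{(l)}}{\mathcal Z}=\sum_k\frac{(-1)^{k+\binom k2}}{l!\,k!}\sum_{J\in[n]^{l+k}}\pf_J(P,Ph_+)\,\Phi_{l,k}(\uu_J)\prod_{j\in J}W(u_j)\frac{a(2u_j)}c .
\]
We may sum over all lists in $[n]$, since $W(u_j)=0$ for $j>s$ and the Pfaffian vanishes when an index is repeated.

Let $\delta_j$ denote evaluation at $u_j$. The inner sum is the value on a function of $l+k$ variables of an exterior product of the tensors $\sum P_{ij}\delta_i\otimes\delta_j$ and $\sum(Ph_+)_i\delta_i$. These tensors depend only on the span of the $\delta_j$, and can be computed in any basis of it. Choose the basis that sends $F$ to the divided differences of $\nu F$ with respect to $w$. As all $u_j\to\omega$, this basis tends to the functionals $F\mapsto\oint z^j\nu F\,\frac{dw}{2\pi\ii w}$, $0\le j<n$. This gives \eqref{eq.exact}.
\end{proof}

\section{The inverse of the matrix}\label{sec.inv}

Constants implied by $O(\cdot)$ and $\lesssim$ do not depend on $n$, and $\|\cdot\|$ is the Euclidean or operator norm.

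\subsection{Auxiliary results}

The map $w=\tan\alpha\lambda$ sends the strip $|\Re\lambda|<\omega$ onto the unit disc. It sends $u=0$ to $w=1$ and the ends of the strip to $\pm\ii$. For small $\epsilon>0$, let $\Omega$ be the image of $|\Re\lambda|\le\omega+\epsilon$. It is bounded by two circular arcs, which leave the unit circle at $\pm\ii$ at a positive angle.

\begin{lemma}\label{lem.symbol}
The functions $B(w,w')=(1-ww')M(w,w')$ and $\nu h_+$ are bounded and analytic on $\Omega^2$ and $\Omega$. On the unit circle,
\[
B(w,1/w)=(w-1/w)\,\psi(w),\qquad \psi(w)=D(w)D(1/w),
\]
where $\psi$ is positive with absolutely summable Fourier coefficients, $D^{\pm1}$ are bounded and analytic on $\Omega$, and $D(1)>0$. Moreover, as $u,v\to0$,
\begin{equation}\label{eq.local}
\nu(u)\nu(v)Q(u,v)\sim\nu(u)\nu(v)\widetilde Q(u,v)\sim D(1)^2\,\Sigma(u,v),
\end{equation}
and in the diagonal classes $(\nu h_+)(0)=D(1)$.
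\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq.B}
B=\frac{\sin(v-u)Z_2(u,v)}{d(u)d(v)}\cdot\frac{\sin\alpha(u+v)}{a(u+v)\,b(u+v)} .
\end{equation}
The first factor is a ratio of trigonometric polynomials of degree $3$ in each variable, with no poles in the strip. In the second, the poles at $u+v=0$ and $4\omega$ cancel, and $\alpha\le2$. So $B$ is bounded, and similarly $\nu h_+$.

For $|w|=1$ and $w'=1/w$ we have $v=\bar u$ and $\Re u\in\{0,2\omega\}$. Then
\[
B(w,1/w)=\ii\alpha\sinh(2\Im\lambda)\,\frac{|h_0(u)|^2+\mathbf 1_{\Re u=0}\,|h_+(u)|^2}{|d(u)|^2}.
\]
Thus $\psi(w)=\psi(1/w)>0$. On thin strips around the two lines, $\psi$ is analytic and tends to one and the same positive constant at all four ends, with error $O(e^{-2|\Im\lambda|})$. So $\psi$ is H\"older continuous on the circle, and it has no zeros on these strips if $\epsilon$ is small. Moving the contour to $\partial\Omega$ shows that its $j$th Fourier coefficient is $O(|j|^{-1-1/\alpha})$.

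Let $D$ be the Szeg\H o function of $\psi$. By H\"older continuity, $\log D$ is bounded in the disc, and $D(w)=\psi(w)/D(1/w)$ continues it to $\Omega$.

Finally, $\nu(u)\nu(v)Q$ and $\nu(u)\nu(v)\widetilde Q$ are $\frac{\sin(v-u)}{\sin(v+u)}$ times analytic functions that agree at the origin. Their common value is $\psi(1)$ by the definition of $B$. In the diagonal classes it is also $(\nu h_+)(0)^2$.
\end{proof}

For three of the classes, the next lemma uses a positive commutator argument in the spirit of Mourre's. The use of Laplace transforms for six-vertex determinants goes back to \cite{ZJ}.

\begin{lemma}\label{lem.norm}
For large even $n$, the matrix $M_n$ is invertible and $\|M_n^{-1}\|\lesssim n$.
\end{lemma}

\begin{proof}
\emph{Case 1: $\OA$, $\OT$ and $\DA$.} Write $d(u)=g(u)\cos\vartheta\lambda$, where $(g,\vartheta)=(\sin2u,1)$ in the off-diagonal classes and $(g,\vartheta)=(\cos u,2)$ in $\DA$. On real polynomials of degree less than $n$, put
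\[
\langle p,q\rangle=p(\partial_\lambda)\,q(\partial_{\lambda'})\frac{Q(u,v)}{g(u)g(v)}\Big|_{\lambda=\lambda'=0},\qquad
\|p\|^2=\int_{\mathbb R}\frac{(\Re p(t+\ii\vartheta))^2}{2\alpha\cosh2\omega t}\,dt .
\]
With $\chi=\cos\vartheta\lambda/\cos\alpha\lambda$, the inner product of $e^{\lambda t}$ and $e^{\lambda' t}$ for this norm is
\[
\frac{\cos\vartheta\lambda\cos\vartheta\lambda'}{\cos\alpha(\lambda+\lambda')}=\frac{\chi(\lambda)\chi(\lambda')}{1-ww'}.
\]
So the coefficients of $w^j$ in $e^{\lambda t}/\chi$ are orthonormal polynomials. In this basis the matrix of $\langle\cdot,\cdot\rangle$ is $M_n$. Multiplication by $t$ is dual to
\[
\chi^{-1}\partial_\lambda\,\chi=\alpha(1+w^2)\partial_w+\alpha w-\vartheta\tan\vartheta\lambda,
\]
and $\tan\vartheta\lambda$ is bounded in the disc. Therefore $\|tp\|\lesssim n\|p\|$.

We claim that $\langle tp,p\rangle\gtrsim\|p\|^2$. We have
\[
\frac{c}{a(u+v)b(u+v)}=\int_{\mathbb R}e^{(\lambda+\lambda')t}\mu(t)\,dt,\qquad \mu(t)=\frac{\sinh(\gamma t/2)}{\sinh(\pi t/2)}\ge\frac1{3\cosh2\omega t}.
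\]
A kernel $\sin(\vartheta(\lambda-\lambda'))\,e^{(\lambda+\lambda')t}$ contributes $\vartheta|p(t+\ii\vartheta)|^2$ to $\langle tp,p\rangle$. In the off-diagonal classes this gives $\langle tp,p\rangle=\int|p(t+\ii)|^2\mu\,dt$, and the claim follows. In $\DA$, with $a,b$ evaluated at $u+v$, the identity $2c\cos(u+v)=2a-b$ gives
\[
\frac{Q(u,v)}{\cos u\cos v}=\sin2(\lambda-\lambda')\,\frac c{ab}-\sin(\lambda-\lambda')\Big(\frac1b-\frac1a\Big).
\]
Here $1/b-1/a$ is the Laplace transform of $\mu(t)\tanh(\pi t/2)$. By Lemma \ref{lem.A1},
\[
\langle tp,p\rangle=2\int|p(t+2\ii)|^2\mu\,dt-\int|p(t+\ii)|^2\mu\tanh\frac{\pi t}2\,dt\ \ge\ \frac1{20}\int|p(t+2\ii)|^2\mu\,dt,
\]
which proves the claim.

The singular values of a real skew-symmetric matrix of even order have even multiplicity. So the smallest one, $\varsigma$, has a singular vector $p\ne0$ of degree at most $n-2$. Then $\|p\|^2\lesssim\langle tp,p\rangle\le\varsigma\|tp\|\|p\|\lesssim n\varsigma\|p\|^2$.

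\smallskip
\emph{Case 2: $\DT$.} Put $x=\tan\lambda$, $x'=\tan\lambda'$, $A_1(x)=1-2x-x^2$ and $A_2(x)=(1+x)^2(1-x)$. Then \eqref{eq.B} becomes
\[
B=\frac{(x-x')\big(2(1+x+x'-xx')+A_1(x)A_1(x')\big)}{A_2(x)A_2(x')}=\frac{A_1(x')}{A_2(x')}-\frac{A_1(x)}{A_2(x)} .
\]
Hence $M_n$ is the Toeplitz matrix with symbol $(w-1/w)\psi$.

Suppose $M_np=f$. Identify vectors with polynomials, and put $q=(w^2-1)p$. If $\mathcal T$ is the Toeplitz matrix of order $n+2$ with symbol $\psi$, then $\mathcal Tq=(\xi_0,f_0,\dots,f_{n-1},\xi_1)$ for some $\xi_0,\xi_1$. Since $\psi$ is positive with summable coefficients, Baxter's theorem \cite{Bax} applies. It says that $\mathcal T^{-1}$ is bounded on $\ell^1$ uniformly in $n$, and that its first column $q_1$ converges in $\ell^1$ to $1/(D(0)D)$. Thus
\[
q=q_0+\xi_0q_1(w)+\xi_1w^{n+1}q_1(1/w),\qquad\|q_0\|_1\lesssim\|f\|_1 .
\]
As $n$ is even, $q(\pm1)=0$ gives $(\xi_0\pm\xi_1)q_1(\pm1)=-q_0(\pm1)$. So $\|p\|_\infty\le\|q\|_1\lesssim\|f\|_1$. Hence $M_n^{-1}$ exists and has bounded entries.
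\end{proof}

\subsection{Asymptotics of the inverse}

The bound just proved is crude. We now sharpen it by the Wiener--Hopf method and skew-symmetry. Put
\[
e_n(z)=\frac{z^n}{(z-1/z)D(1/z)},\qquad \mathcal S=\{z:\ 0<|z-1|\le\delta,\ \ |z|-1\ge\tfrac12|z-1|\},
\]
where $\delta>0$ is small and fixed.

\begin{proposition}\label{prop.inv}
Let $z,y\in\mathcal S$ satisfy $1\le n^{1/3}|z-1|\le L$ and $1\le n^{1/3}|y-1|\le L$. Then, uniformly in $L$,
\[
\Lambda_n(z,y)=e_n(z)e_n(y)\Big(\frac{z-y}{zy-1}+O(L^3n^{-1/6})\Big).
\]
In the diagonal classes, also $\Pi_n(y)=e_n(y)\big(1+O(L^3n^{-1/6})\big)$.
\end{proposition}

\begin{proof}
\emph{Step 1: an equation on the unit circle.} Let $y\in\mathcal S$ with $|y-1|\ge n^{-2/3}$, and put $p(z)=\sum p_jz^j=-\Lambda_n(z,y)$. By Lemma \ref{lem.norm},
\begin{equation}\label{eq.pnorm}
\|p\|\lesssim n\,|y|^n|y-1|^{-1/2}.
\end{equation}
The function $G(w)=\sum_{i\ge0}\sum_{j<n}m_{ij}w^ip_j$ is the integral of $M(w,w')\,p(1/w')\frac{dw'}{2\pi\ii w'}$ over a small circle around $0$. Its first $n$ coefficients are $1,y,\dots,y^{n-1}$. Move the circle to $\partial\Omega$, crossing the pole $w'=1/w$. This gives
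\begin{equation}\label{eq.WH}
G(w)=\frac{(yw)^n-1}{yw-1}+w^nH(w)=(w-1/w)\psi(w)p(w)+E(w),
\end{equation}
where $H$ is bounded and analytic in the disc, and $E$ is the integral over $\partial\Omega$.

Let $\varrho(w)$ be the distance from $w$ to $\{\pm\ii\}$. For $w\in\Omega$ with $|w|\ge1$, and $w'\in\partial\Omega$, we have
\[
|1-ww'|\gtrsim\varrho(w)+\varrho(w'),\qquad |p(1/w')|\lesssim\|p\|\varrho(w')^{-1/2}.
\]
So $E$ is analytic at such $w$, and $|E(w)|\lesssim\|p\|\varrho(w)^{-1/2}$. Put $E_1=E+1/(yw-1)$.

\emph{Step 2: projection.} Divide \eqref{eq.WH} by $w^nD(w)$ and integrate against $\frac{dw}{2\pi\ii(z-w)}$ over the unit circle, where $z\in\mathcal S$. The term $H/D$ gives $0$. The function $p/e_n$ is bounded and analytic outside the disc, so it gives $p(z)/e_n(z)$ plus a constant. In the term with $E_1$, move the contour to $\partial\Omega$, crossing $w=z$. We obtain
\[
\frac{p(z)}{e_n(z)}+\frac{E_1(z)}{z^nD(z)}=\frac{y^n}{D(1/y)(zy-1)}+\text{const}-\oint_{\partial\Omega}\frac{E_1(w)}{w^nD(w)}\,\frac{dw}{2\pi\ii(z-w)} .
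\]
Divide by $e_n(y)$ and use $\frac{y-1/y}{zy-1}=\frac{y-z}{zy-1}+\frac1y$. The result is
\begin{equation}\label{eq.R}
-\frac{\Lambda_n(z,y)}{e_n(z)e_n(y)}+\frac{E_1(z)}{z^nD(z)e_n(y)}=\frac{y-z}{zy-1}+R_y(z),
\end{equation}
where $R_y$ is analytic on the whole disc $|z-1|\le\delta$. Since $\int_{\partial\Omega}|w|^{-n}\varrho(w)^{-1/2}|dw|\lesssim n^{-1/2}$, the bound \eqref{eq.pnorm} gives, on this disc,
\begin{equation}\label{eq.Rder}
|R_y'|+|R_y''|\lesssim n^{1/2}|y-1|^{1/2}.
\end{equation}

\emph{Step 3: skew-symmetry.} If also $|z-1|\ge n^{-2/3}$, the second term of \eqref{eq.R} is $O(n^{-10})$. Because $\Lambda_n$ is skew-symmetric,
\[
R_y(z)+R_z(y)=O(n^{-10}),\qquad\text{and in particular}\qquad R_y(y)=O(n^{-10}).
\]
Now let $y$ be as in the statement, and let $z_0=1+n^{-2/3}$. By \eqref{eq.Rder} for $R_{z_0}$,
\[
|R_y(z_0)|=|R_{z_0}(y)|+O(n^{-10})\lesssim n^{1/6}|y-z_0| .
\]
Interpolate $R_y$ linearly at $y$ and $z_0$, and bound the error by \eqref{eq.Rder}. For every $z$ in the disc with $|z-1|\le Ln^{-1/3}$,
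\[
|R_y(z)|\lesssim n^{1/6}\,Ln^{-1/3}+n^{1/2}(Ln^{-1/3})^{5/2}\lesssim L^3n^{-1/6}.
\]
This proves the first claim.

For the second, let $z\to1$ in \eqref{eq.R}. This gives $E_1(1)=D(1)e_n(y)(1+R_y(1))$. Since $Q(0,v)=h_+(0)h_+(v)$, we have $E(1)=G(1)=D(1)\sum_j\beta_jp_j=D(1)\Pi_n(y)$. The remaining term $1/(y-1)$ is negligible compared with $e_n(y)$.
\end{proof}

\section{Proof of Theorem \ref{thm.main2}}\label{sec.proof}

The series \eqref{eq.exact} is not a Fredholm expansion, because it contains the order $k^2$ factors $I_{ij}$. We choose a contour on which all but $O(k)$ of them have modulus at most $1$.

\subsection{The contour}

Let $\mathcal L$ be the closure of $\{u:\ 0<\Re u<\pi/4,\ |\arg\tan2u|<\pi/4\}$. It is a compact lens with right-angled corners at $0$ and $\pi/4$, and $\omega$ lies in its interior.

\begin{lemma}\label{lem.lens}
For $u_i,u_j\in\mathcal L$, all the factors $I_{ij}$ are analytic and bounded. If $l<i<j$, then $|I_{ij}|\le1$.
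\end{lemma}

\begin{proof}
The denominators do not vanish, since $|\Re(u_i-u_j)|\le\pi/4<\gamma\le\pi/2$. For $l<i<j$,
\[
I_{ij}=\frac{\cos2(u_i+u_j)-\cos2\gamma}{\cos2(u_i-u_j)-\cos2\gamma}=\frac{\xi-1}{\xi+1},\qquad
\xi=\cot2u_i\cot2u_j-\frac{\cos2\gamma}{\sin2u_i\sin2u_j}.
\]
Inside $\mathcal L$, both $\cot2u$ and $1/\sin2u=\sqrt{1+\cot^22u}$ have argument at most $\pi/4$ in absolute value. Since $\cos2\gamma<0$, it follows that $\Re\xi\ge0$.
\end{proof}

Write $z^nW(u)=\exp\big(nS(u)+(s-\kappa n)S_1(u)\big)$, where
\begin{gather*}
S=\log\tan\Big(\frac\pi4+\alpha u\Big)+\log\frac{\sin(\omega-u)}{\sin(\omega+u)}+\kappa S_1,\qquad
S_1=\log\frac{\sin(3\omega+u)\sin(\omega+u)}{\sin(3\omega-u)\sin(\omega-u)} .
\end{gather*}
Both functions vanish at $0$. With our values of $\kappa$, differentiation gives
\begin{equation}\label{eq.S}
S'(u)=\frac{3(1-\cos u)}{\cos3u}\quad(\omega=\tfrac\pi6),\qquad\quad S'(u)=\frac{4\sin^2u}{\cos4u}\quad(\omega=\tfrac\pi8).
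\end{equation}
So $S=(\theta u)^3/3+O(u^5)$, with $\theta^3=3/2$ and $4$, respectively. Also $S_1'(0)=2\sqrt3$ and $4\sqrt2$, respectively. In both cases $\tau=\theta/S_1'(0)$. By Lemma \ref{lem.A2}, $\Re S<0$ on $\partial\mathcal L\setminus\{0\}$.

Let $\Gamma_n$ be the boundary of $\mathcal L\cap\{\Re u\ge n^{-1/3}\}$, and put $\zeta=\theta n^{1/3}u$. For $s=s_n$ and some $c_0>0$, the preceding facts give
\begin{equation}\label{eq.decay}
|z^nW(u)|\lesssim e^{-c_0|\zeta|^3}\ \text{ on }\Gamma_n,\qquad z^nW(u)\to e^{\zeta^3/3-r\zeta}\ \text{ locally uniformly in }\zeta .
\end{equation}

The poles of $Q$ at $a(u_i+u_j)=0$, and of $\widetilde Q$ at $a(-u_i-u_j)=0$, are cancelled by $I_{ij}$. So in $\mathcal L\setminus\{0\}$ the integrand of \eqref{eq.exact} is singular only at $u_j=\omega$, and we may move all contours to $\Gamma_n$. On it, $dw/w=-2\alpha\,du/\cos2\alpha u$ has bounded density.

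\subsection{Domination}

Fix $l$, and let $m=l+k$. Below, $C$ may depend on $l$ and on the sequence $s_n$.

Expand the two Pfaffians in $\Phi_{l,k}\prod\nu(u_j)$ over matchings. There are at most $C^{k+1}k^{k/2}$ terms. In each, attach $I_{ij}$ to the entry of every matched pair $\{i,j\}$. These products are bounded, because $\sin(v-u)/\sin(v+u)$ is bounded on $\mathcal L^2$. Lemma \ref{lem.lens} bounds the remaining factors, so
\[
\Big|\Phi_{l,k}(\uu)\prod_j\nu(u_j)\Big|\le C^{k+1}k^{k/2}.
\]

Put $g_j=Cn^{1/3}|z_j|^n(1+|\zeta_j|)^6$. On $\Gamma_n$ we have $|\Lambda_n(z_i,z_j)|\le g_ig_j$ and $|\Pi_n(z_j)|\le g_j$. If the variables are all close to $0$, this follows from Proposition \ref{prop.inv}. Otherwise one of them has $|\zeta|\gtrsim n^{1/3}$, and it follows from Lemma \ref{lem.norm}, since $|z|\ge1$ on $\mathcal L$. Hadamard's inequality now gives
\[
|\pf(\Lambda_n,\Pi_n)(z_1,\dots,z_m)|\le(m+1)^{(m+1)/4}\prod_jg_j .
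\]
By \eqref{eq.decay}, the $k$th term of \eqref{eq.exact} is at most $C^{k+1}k^{3k/4}/k!$, uniformly in $n$. This is summable. We may therefore pass to the limit inside the sum and the integrals.

\subsection{The limit}

Consider a diagonal class. For bounded $\zeta$ we have $z-1\sim2\alpha u$, and so $e_n(z)\sim z^n/(4\alpha D(1)u)$. By Proposition \ref{prop.inv} and Lemma \ref{lem.symbol},
\begin{align*}
\pf(\Lambda_n,\Pi_n)\prod_je_n(z_j)^{-1}&\to(-1)^{\lfloor m/2\rfloor}\pf(\Sigma,1)(\zeta_1,\dots,\zeta_m),\\
\Phi_{l,k}\prod_j\nu(u_j)&\to D(1)^m\pf(\Sigma,1)(\zeta_1,\dots,\zeta_l)\,\pf(\Sigma,1)(\zeta_{l+1},\dots,\zeta_m).
\end{align*}
The minus sign in $dw/w$ reverses the orientation of $\Gamma_n$. The limiting contour thus runs from $\infty e^{-\ii\pi/4}$ to $\infty e^{\ii\pi/4}$ in the right half-plane. Hence $\PP(N_n(s_n)=l)$ converges to
\begin{multline*}
\pi_l=\sum_{k\ge0}\frac{(-1)^{\lfloor m/2\rfloor+k(k+1)/2}}{l!\,k!}\int\pf(\Sigma,1)(\zeta_1,\dots,\zeta_l)\,\pf(\Sigma,1)(\zeta_{l+1},\dots,\zeta_m)\\
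\times\pf(\Sigma,1)(\zeta_1,\dots,\zeta_m)\prod_{j=1}^m\frac{e^{\zeta_j^3/3-r\zeta_j}}{2\zeta_j}\,\frac{d\zeta_j}{2\pi\ii}.
\end{multline*}

Multiply by $x^l$ and sum over $l$. The double series converges absolutely, by Hadamard's inequality. For fixed $m$ we may antisymmetrize the product of the first two Pfaffians. Let $\mathbf 1$ be the constant function, viewed as an element of degree one in the exterior algebra. The sum over $l+k=m$ is then the degree $m$ part of
\[
(1+x\mathbf 1)\wedge e^{x^2\Sigma}\wedge(1-\mathbf 1)\wedge e^{-\Sigma}=\big(1+(x-1)\mathbf 1\big)\wedge e^{(x^2-1)\Sigma}.
\]
By \eqref{eq.schur},
\[
\sum_l\pi_lx^l=\sum_{m\ge0}\frac{(1-x^2)^{\lfloor m/2\rfloor}(x-1)^{m\bmod2}}{m!}\int\det\Big[\frac1{\zeta_i+\zeta_j}\Big]\prod_je^{\zeta_j^3/3-r\zeta_j}\frac{d\zeta_j}{2\pi\ii}.
\]
Insert $\frac1{\zeta_i+\zeta_j}=\int_0^\infty e^{-x_i(\zeta_i+\zeta_j)}dx_i$ and $\Ai(t)=\int e^{\zeta^3/3-t\zeta}\frac{d\zeta}{2\pi\ii}$. The last integral becomes $m!\,t_m(r)$, so the sum is $G_1(x)$.

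In an off-diagonal class $h_+=0$. The same computation applies with $\mathbf 1$ replaced by $0$, and gives $G_4(x)$. Since $G_1(1)=G_4(1)=1$, no mass is lost. Together with Lemma \ref{lem.mono}, this proves Theorem \ref{thm.main2}, and hence Theorem \ref{thm.main1}. \qed

\section{Open problems}\label{sec.open}

Theorem \ref{thm.main2} concerns the height at one point of the axis.

\begin{problem}
Prove that the level lines of the height function converge jointly, in a window of size $n^{2/3}\times n^{1/3}$ at the axis, to a half-space Airy line ensemble.
\end{problem}

Proposition \ref{prop.shuffle} holds for every $\gamma$ and every strength of the diagonal weights $h_\pm$.

\begin{problem}
Give each non-zero diagonal entry a weight of order $n^{-1/3}$. Does this produce a crossover between $F_4$ and $F_1$?
\end{problem}

\begin{problem}
Prove Theorem \ref{thm.main1} for ASMs and tilings that are symmetric about both diagonals.
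\end{problem}

\appendix
\section{Two inequalities}\label{sec.app}

\subsection{A comparison of weights}

\begin{lemma}\label{lem.A1}
Let $\mu(t)=1/(1+2\cosh(\pi t/3))$. For every real polynomial $p$,
\[
\int_{\mathbb R}|p(t+\ii)|^2\mu(t)\tanh\frac{\pi t}2\,dt\le\frac{39}{20}\int_{\mathbb R}|p(t+2\ii)|^2\mu(t)\,dt .
\]
\end{lemma}

\begin{proof}
The function $f(t)=(2\cosh\frac{\pi t}8)^{-4/3}$ is analytic for $|\Im t|<4$ and real on $\mathbb R$. By Plancherel's theorem,
\[
\int|(pf)(t+\ii\vartheta)|^2dt=\frac1{2\pi}\int|\widehat{pf}(\xi)|^2\cosh(2\vartheta\xi)\,d\xi ,
\]
which increases with $\vartheta\in[0,2]$. So it suffices to prove
\[
\mu(t)\tanh\tfrac{\pi t}2\le\tfrac32|f(t+\ii)|^2,\qquad|f(t+2\ii)|^2\le\tfrac{13}{10}\mu(t).
\]
With $x=e^{-\pi t/3}$ we have $\mu=\frac x{1+x+x^2}$ and $\mu\tanh\frac{\pi t}2=\frac{x(1-x)}{1+x^3}$. Also
\[
|f(t+\ii)|^2=x\big(1+\sqrt2\,x^{3/4}+x^{3/2}\big)^{-4/3},\qquad |f(t+2\ii)|^2=x\big(1+x^{3/2}\big)^{-4/3}.
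\]
The first inequality is trivial for $x\ge1$. For $0<x<1$, H\"older's inequality gives
\[
(1-x)\big(1+\sqrt2\,x^{3/4}+x^{3/2}\big)^{4/3}\le\big(\tfrac{13}8\big)^{1/3}(1-x)(1+2x+2x^2)<1.176\cdot1.273<\tfrac32 ,
\]
since $1+x-2x^3\le1+\frac{2}{3\sqrt6}$. The second follows from
\[
1+x+x^2=\tfrac12(1+x)^2+\tfrac12(1+x^2)\le\tfrac12\big(2^{2/3}+1\big)\big(1+x^{3/2}\big)^{4/3}. \qedhere
\]
\end{proof}

\subsection{Descent along the lens}

\begin{lemma}\label{lem.A2}
$\Re S$ is strictly decreasing along each arc of $\partial\mathcal L$ from $0$ to $\pi/4$.
\end{lemma}

\begin{proof}
By conjugation it suffices to treat the arc $\tan2u=\rho e^{\ii\pi/4}$, $\rho>0$. On it $\rho\,du/d\rho=\frac14\sin4u$, and $V=1/\cos2u=\sqrt{1+\ii\rho^2}$ has argument in $(0,\pi/4)$. For $\omega=\pi/8$, \eqref{eq.S} gives
\[
\rho\frac{dS}{d\rho}=\frac{\rho^3e^{3\pi\ii/4}}{(1+\rho^4)(1+1/V)},
\]
whose argument lies in $(3\pi/4,\pi)$.

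For $\omega=\pi/6$ it gives
\[
\rho\frac{dS}{d\rho}=\frac{3\sin^3u}{(2-V)(1+\cos u)} .
\]
Write $V=1+te^{\ii\phi}$ with $t>0$ and $0<\phi<\pi/2$. From $\Re V^2=1$ we get $\cos\phi\le t/2$. Since $2\sin^2u=(V-1)/V$, the argument of $\rho\,dS/d\rho$ is $\phi_1+\phi_2+\phi_3$, where
\begin{align*}
\phi_1&=\arg\frac{V-1}{V(2-V)}=\arg\big((1-t^2)\cos\phi+\ii(1+t^2)\sin\phi\big)\in(0,\pi),\\
\phi_2&=\arg\sin u=\tfrac12(\phi-\arg V)\in(0,\tfrac\pi4),\qquad \phi_3=-\arg(1+\cos u)\in(0,\tfrac\pi4).
\end{align*}
The sum is less than $3\pi/2$. If $t\ge1$, then $\phi_1\ge\pi/2$. If $t<1$, then $\phi>\pi/3$ and $\arg V\le\phi/2$, so $\phi_2>\pi/12$. In that case also
\[
\cot\phi_1\le\frac{t(1-t^2)}{\sqrt3}\le\frac29<\cot\frac{5\pi}{12}.
\]
So the sum always exceeds $\pi/2$, and $\Re\, dS/d\rho<0$.
\end{proof}

\end{document}
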